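\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\operatorname{\mathbf{E}}}
\renewcommand{\Pr}{\operatorname{\mathbf{Pr}}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\Hyb}{\mathrm{Hyb}}
\newcommand{\cC}{\mathcal{C}_{k,d}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\qq}{\mathbf{q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Learning Functions of Polynomial Threshold Functions\\ under Product Distributions}
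\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A degree-$d$ \emph{polynomial threshold function} (PTF) is the sign of a real polynomial of degree at most $d$. A single PTF can be learned by linear programming, but Boolean combinations of PTFs are much less well understood. Even under the uniform distribution on $\{0,1\}^n$, the known algorithms need time $n^{\poly(1/\eps)}$ to reach error $\eps$. At $\eps=1/n$ we know of no earlier $2^{o(n)}$-time algorithm for an intersection of two quadratic threshold functions.

We give a quasi-polynomial time algorithm. For all constants $k$ and $d$, it learns an arbitrary Boolean function of $k$ degree-$d$ PTFs, under an arbitrary unknown product distribution on $n$ integers of $b$ bits each, in time $(nb/\eps)^{O(\log n)}$. It uses only random examples and makes no assumption on weights or margins. We obtain the same bound for every permutation-invariant distribution on $\{0,1\}^n$. The proof combines boosting with a robust Chow-type theorem for statistics that depend on the current hypothesis.
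\end{abstract}

\section{Introduction}

This paper is about learning sets described by a few polynomial inequalities. The target is a function
\[
f(x)=F\big(\sign(p_1(x)),\dots,\sign(p_k(x))\big),
\]
where $p_1,\dots,p_k$ are unknown polynomials of degree at most $d$ in $n$ variables and $F$ is an unknown Boolean function. We regard $k$ and $d$ as constants. Examples include intersections of halfspaces, unions of ellipsoids, and classifiers computed by networks with a constant number of piecewise polynomial gates. The learner sees pairs $(x,f(x))$ with $x$ drawn at random, and must output a hypothesis of error at most $\eps$.

When $k=1$ this is a linear program over the monomials. When $k=2$ linearization fails, since an intersection of two halfspaces on $\{0,1\}^n$ can have threshold degree $\Omega(n)$ \cite{She13}. Much of the work on the problem has therefore assumed that the coordinates of $x$ are independent.

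For $d=1$ and the uniform distribution, Klivans, O'Donnell and Servedio \cite{KOS04} obtained running time $n^{O(k^2/\eps^2)}$, and also quasi-polynomial time when the weights are polynomially bounded integers. Bounds of the form $n^{\poly(1/\eps)}$ were extended to product distributions by Blais, O'Donnell and Wimmer \cite{BOW10} and to permutation-invariant distributions by Wimmer \cite{Wim10}. For larger $d$, a sequence of sensitivity bounds \cite{DHK10,Kan14,OAI26} has led to running time $n^{O(k^2d^2/\eps^2)}$ under the uniform distribution. These $n^{\poly(1/\eps)}$ bounds come from approximating $f$ by a polynomial, for which even the majority function needs degree $(1/\eps)^{\Omega(1)}$.

Other methods apply in other settings. Gopalan, Klivans and Meka \cite{GKM12} learn functions of $k$ halfspaces under product distributions on the cube in time $O((nk/\eps)^{k+1})$, using membership queries. For continuous inputs, Diakonikolas et al.\ \cite{DKMRT26} recently studied intersections of quadratic PTFs through dimension reduction. Alman, Patel and Servedio \cite{APS26} learn functions of $k$ halfspaces under every distribution in time $2^{\sqrt n(\log n)^{O(k)}}$. As they observe, theirs was the first $2^{o(n)}$ bound at $\eps=1/n$ even for two halfspaces under the uniform distribution. For $d\ge2$ their algorithm has to be run in dimension $\Theta(n^d)$, where it is slower than tabulating $f$. This leaves open whether functions of PTFs on the cube can be learned to inverse polynomial error in subexponential time.

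\medskip
\noindent{\bf Our Results.}
We answer this question affirmatively, for all product distributions.

\medskip
\noindent{\bf Main Theorem (product distributions, informal statement).}
\emph{For fixed $k$ and $d$, functions of $k$ degree-$d$ PTFs can be learned to error $\eps$ from random examples in time $(nb/\eps)^{O(\log n)}$, whenever the coordinates of an example are independent $b$-bit integers.}

\medskip
The learner is not told the marginals, and they may be arbitrarily skewed. The precise statement is Theorem~\ref{thm:product}. Our second result, Theorem~\ref{thm:symmetric}, replaces independence by symmetry.

\medskip
\noindent{\bf Main Theorem (symmetric distributions, informal statement).}
\emph{The same class can be learned in time $(n/\eps)^{O(\log n)}$ under every permutation-invariant distribution on $\{0,1\}^n$.}

\medskip
On the cube, then, the exponent of $n$ drops from $\poly(1/\eps)$ to $O(\log(n/\eps))$. We do not obtain polynomial time, and for constant $\eps$ the earlier algorithms are faster. The constant in our exponent comes from Ramsey's theorem and grows very rapidly with $kd$.

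\medskip
\noindent{\bf Discussion and Our Approach.}
Our starting point is the solution of the Inverse Shapley Value Problem by De, Diakonikolas and Servedio \cite{DDS12}, which builds on work on the Chow parameters \cite{Chow61,OS11,DDFS14}. They set up Fourier coefficients for a non-product distribution suited to their problem, and prove that any bounded function which nearly matches the target's coefficients is close to the target in $\ell_1$. They then construct such a function with the boosting procedure of Trevisan, Tulsiani and Vadhan \cite{TTV09}. We follow this plan. We also borrow their device of studying a symmetric distribution through biased product distributions, one weight level at a time. Two obstacles have to be overcome.

\medskip
\noindent{\bf First challenge: finding statistics that determine the target.}
Ordinary low-degree coefficients are poorly suited to our class. The robust Chow theorem of Diakonikolas and Kane \cite{DK19} for a single PTF has an Ackermann-type loss. For two halfspaces, \cite{She13} and linear programming duality show that even the exact coefficients of degree $o(n)$ need not determine $f$ among bounded functions.

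We let the statistics depend on the current hypothesis $g$. Take a set $A$ on which $g$ is undecided. We build a random walk inside $A$ whose steps are edges of constant-dimensional cubes contained in $A$. The slowly varying functions of this walk take the place of low-degree polynomials. To connect them with $f$ we use the product $q=p_1\cdots p_k$. (Multiplying by a polynomial that vanishes on the boundary is a familiar step in continuous moment problems \cite{LP15}.) We show that either some moments of $q$ along the cubes distinguish $f$ from $g$, or $fq$ varies slowly. In the second case, $O(\log n)$ steps of the walk overwrite all but a constant number of coordinates while retaining an inverse polynomial amount of information about $f$. The use of a logarithmic power to isolate large eigenvalues is in the spirit of \cite{ABS10}.

\medskip
\noindent{\bf Second challenge: evaluating a hypothesis that calls itself.}
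To compute one of our statistics at $x$ we must evaluate $g$ at many other points. After polynomially many rounds of boosting, naive recursion would take exponential time. We arrange that each of these points arises from $x$ by overwriting blocks of coordinates with stored examples, and that only $O(\log n)$ different blocks are ever used. The entire recursion then stays inside a set of quasi-polynomial size. Hybrids of an input with stored strings also occur in \cite{GKM12,CIKK16}, where they are labeled by membership queries. Here only the hypothesis is evaluated on them.

\medskip
\noindent{\bf Organization.}
Section~\ref{sec:prelim} collects notation and standard tools. Section~\ref{sec:walk} constructs the walk, and Section~\ref{sec:sens} proves the inequality that relates sign changes of the $p_i$ to their product. Section~\ref{sec:tool} treats boosting and evaluation. The main theorems are proved in Section~\ref{sec:main}, and Section~\ref{sec:concl} lists open questions.

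\section{Preliminaries}\label{sec:prelim}

\noindent{\bf Notation and terminology.}
Fix $k,d\ge1$ and put $D=kd$. All implicit constants may depend on $k$ and $d$, and on nothing else. Let $n\ge2$, $b\ge1$, $0<\eps\le1/2$ and
\[
K=nb/\eps,\qquad \Omega=\{-2^b,\dots,2^b\}^n .
\]
Throughout, $\mu$ is a product distribution on $\Omega$, and $s$ bounds the support size of each of its marginals. Bounds written as $\poly(K)$ do not depend on $s$. We write $\ip{\varphi,\psi}=\E_{x\sim\mu}[\varphi(x)\psi(x)]$ and $\|\varphi\|^2=\ip{\varphi,\varphi}$. A \emph{test} is a function from $\Omega$ to $[-1,1]$. We identify points of $\{0,1\}^r$ with subsets of $[r]$.

\medskip
\noindent{\bf The functions that we consider.}
Let $\cC$ be the class of functions $F(\sign(p_1),\dots,\sign(p_k))$ on $\Omega$, where $F$ is $\{0,1\}$-valued, each $p_i$ has degree at most $d$, and $\sign(0)=1$. Let $N=\binom{n+D}{D}$, and let $\mm(x)\in\R^N$ list the monomials of degree at most $D$. Put $W=(N\cdot N!\cdot2^{bdN})^k$. Then $\log W\le\poly(K)$, and $\|\mm(x)\|_2\le W$ on $\Omega$.

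\begin{fact}\label{fact:weights}
Every function in $\cC$ has a representation in which $q=p_1\cdots p_k$ satisfies $|q|\ge1$ on $\Omega$ and has a coefficient vector $\qq$ with $\|\qq\|_2\le W$.
\end{fact}

This is the usual weight bound \cite{MTT61}. After slightly increasing its constant term and rescaling, $p_i$ satisfies the linear system that asks for $p_i(x)\ge1$ or $p_i(x)\le-1$, as appropriate, at each $x\in\Omega$. By Cramer's rule this system has an integer solution with entries at most $N!\,2^{bdN}$ in magnitude. We always use such a representation, so no $p_i$ vanishes on $\Omega$.

The values of $q$ may span exponentially many orders of magnitude. The next theorem finds a set on which $q$ is well scaled, without knowing $q$. It is a form of the outlier removal of Dunagan and Vempala \cite{DV04}, and we prove it in Appendix~\ref{app:outlier}.

\begin{theorem}\label{thm:outlier}
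For each $\beta\ge1/\poly(K)$ there are $\alpha\ge1/\poly(K)$ and a $\poly(K)$-time algorithm as follows. Given samples from $\mu$ and a membership oracle for $R\subseteq\Omega$, it outputs a polynomial inequality, which cuts out a set $A\subseteq R$, and polynomials $e_1,\dots,e_N$ with $|e_a|\le1$ on $A$. If $\mu(R)\ge\beta$ and $q$ is as in Fact~\ref{fact:weights}, then with probability at least $1/2$ we can rescale $q$ so that
\[
|q|\le1\text{ on }A,\qquad \E[\one_Aq^2]\ge\alpha,\qquad q=\sum_a c_ae_a\ \text{ with }\ \|c\|_2\le2 .
\]
\end{theorem}

\noindent{\bf Tools from probability.}
We use Hoeffding's inequality and the Chernoff bound. We also use uniform convergence \cite{AB99}: for a family of sets of VC dimension $V$, a sample of size $O(V/\kappa^2)$ estimates all of their measures to within $\kappa$, with probability at least $1/2$.

\medskip
\noindent{\bf Basic facts about polynomials.}
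If $p$ has degree at most $D$ on $\{0,1\}^u$, then its average over the sets of size $t$ equals $\bar p(t)$ for a univariate polynomial $\bar p$ of degree at most $D$ \cite{MP69}. Markov's inequality for polynomials states that $\max_{[0,u]}|w'|\le(2\deg(w)^2/u)\max_{[0,u]}|w|$.

\medskip
\noindent{\bf Tools from combinatorics.}
We need Ramsey's theorem \cite{Ram30} in the following form. For all $u$ and $c$ there is an $m$ such that every $c$-coloring of the subsets of $[m]$ admits a $u$-element set within which the color of a subset depends only on its size.

A \emph{box} in $[M]^r$ is a set $\prod_{j=1}^r\{a_j,a_j'\}$ with $a_j\ne a_j'$ for every $j$. The next fact is a weak form of a theorem of Erd\H{o}s \cite{Erd64}.

\begin{fact}\label{fact:box}
A subset of $[M]^r$ that contains no box has density at most $(r/M)^{1/2^r}$.
\end{fact}
\begin{proof}
Let the density be $\theta$, and choose all $a_j,a_j'$ independently and uniformly. Applying Cauchy--Schwarz once for each coordinate shows that $\prod_j\{a_j,a_j'\}$ lies in the set with probability at least $\theta^{2^r}$. This event forces $a_j=a_j'$ for some $j$, which has probability at most $r/M$.
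\end{proof}

\section{Analytic Reformulation: A Walk inside an Arbitrary Set}\label{sec:walk}

Fix a set $A\subseteq\Omega$, an even constant $r$, and $\tau\in(0,1)$. Put $M=\lceil r\tau^{-2^r}\rceil$. In this section we define a walk on $A$ and show that its slowly varying functions are close to averages of simple functions. The target $f$ plays no role yet.

\medskip
\noindent{\bf The blocks.}
Let $\cH$ be a list of $\lceil9r\ln n\rceil$ maps $h:[n]\to[r]$ such that
\begin{equation}\label{eq:hash}
\Pr_{h\in\cH}[h(i)=h(i')]\le2/r\qquad\text{for all }i\ne i'.
\end{equation}
By the Chernoff bound, a random list violates this for a given pair with probability at most $n^{-3}$. So a suitable list can be found by sampling and checking. We fix $\cH$ once and for all, and call the $r|\cH|=O(\log n)$ sets $h^{-1}(j)$ \emph{blocks}.

\medskip
\noindent{\bf A cube through a given point.}
A \emph{seed} consists of uniformly random $h\in\cH$, $j\in[r]$ and $\sigma\in[M]^r$, together with \emph{anchors} $y^1,\dots,y^M\sim\mu$, all independent. Given a seed and a point $x$, define $Z:[M]^r\to\Omega$ by
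\[
Z(a)_i=\begin{cases}x_i&\text{if }a_{h(i)}=\sigma_{h(i)},\\ y_i^{a_{h(i)}}&\text{otherwise.}\end{cases}
\]
Thus $Z(\sigma)=x$. Go through the boxes of $[M]^r$ in a fixed order. Select a box if $Z$ maps it into $A$ and it is disjoint from all boxes selected earlier.

Set $I=1$ if $\sigma$ lies in a selected box, and $I=0$ otherwise. When $I=1$ and $S\subseteq[r]$, let $\sigma^S$ be the element of that box which differs from $\sigma$ exactly on $S$, and put $X_S=Z(\sigma^S)$. All the points $X_S$ lie in $A$, and $X_\emptyset=x$. Any expression multiplied by $I$ is read as $0$ when $I=0$.

\begin{lemma}\label{lem:cube}
Fix $h$ and $j$, and let $x\sim\mu$ be independent of the rest of the seed. Then:
\begin{enumerate}
\item[(i)] $\Pr[x\in A\text{ and }I=0]\le\tau$;
\item[(ii)] for each $S_0\subseteq[r]$, conditioned on $I=1$, the tuples $(X_S)_S$ and $(X_{S\triangle S_0})_S$ have the same law;
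\item[(iii)] if $I=1$ and $p$ is a polynomial, then $S\mapsto p(X_S)$ has degree at most $\deg p$ on $\{0,1\}^r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Whatever the value of $\sigma$, the $M$ values that $Z$ uses in coordinate $i$ are independent draws from the $i$-th marginal, and different coordinates are independent. Hence $Z$ is independent of $\sigma$. Condition on $Z$, which determines the selected boxes.

The points of $Z^{-1}(A)$ outside the selected boxes contain no box, so they have density at most $\tau$ by Fact~\ref{fact:box}. This gives (i). The map $\sigma\mapsto\sigma^{S_0}$ permutes each selected box, which gives (ii). For (iii), coordinate $i$ of $X_S$ depends only on whether $h(i)\in S$.
\end{proof}

\noindent{\bf The walk operator.}
One \emph{step} moves from $x$ to $x'=X_{\{j\}}$ if $I=1$, and dies if $I=0$. A surviving step overwrites the block $h^{-1}(j)$ with the corresponding coordinates of one of the $M$ anchors. Define
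\[
P_{h,j}\varphi(x)=\E[I\varphi(x')\mid x,h,j],\qquad P=\E_{h,j}P_{h,j}.
\]
These operators are contractions in the supremum norm. By Lemma~\ref{lem:cube}(ii) they are self-adjoint on $L^2(\mu)$, and
\[
\|P_{h,j}\varphi\|^2\le\E[I\varphi(x')^2\mid h,j]=\E[I\varphi(x)^2\mid h,j]\le\|\varphi\|^2 .
\]
The same symmetry gives a formula for the \emph{energy} $\cE(\varphi)=\ip{\varphi,\varphi-P\varphi}$:
\begin{equation}\label{eq:energy}
\cE(\varphi)=\E[(1-I)\varphi(x)^2]+\tfrac12\E\big[I(\varphi(x)-\varphi(x'))^2\big].
\end{equation}

\noindent{\bf The record of a walk.}
Let $\ell=\lceil(r/2)\log_2n\rceil+4$ and $T=20\ell$. A sequence $\omega$ of $T$ independent seeds defines a $T$-step walk from every starting point. Let $U(\omega)$ be the set of coordinates that lie in none of the $T$ blocks $h^{-1}(j)$ named by the seeds. Call $\omega$ \emph{good} if $|U(\omega)|<r/2$.

\begin{definition}[Record]
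If $\omega$ is good and the walk from $x$ survives all $T$ steps, then $\rec_\omega(x)$ consists of $x_{U(\omega)}$ and the indices of the anchors used in the $T$ steps. Otherwise $\rec_\omega(x)=\bot$.
\end{definition}

For fixed $\omega$, a record other than $\bot$ determines the endpoint of the walk. On the support of $\mu$, the record takes at most $s^{r/2}M^T+1$ values.

\begin{lemma}\label{lem:good}
$\Pr[\omega\text{ is not good}]\le n^{r/2}(3/4)^T$.
\end{lemma}
\begin{proof}
Fix a set $U_0$ of $r/2$ coordinates. By (\ref{eq:hash}), the expected number of pairs in $U_0$ that collide under $h$ is at most $\binom{r/2}{2}\cdot\frac2r\le r/4$. Hence $\E_h|h(U_0)|\ge r/4$, and a random block meets $U_0$ with probability at least $1/4$. Take a union bound over $U_0$.
\end{proof}

\noindent{\bf From small energy to records.}
The following lemma is the analogue, for our walk, of the fact that a noise-stable function is close to a low-degree polynomial.

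\begin{lemma}\label{lem:records}
Suppose $|\varphi|\le1$ and $\cE(\varphi)\le10^{-4}\|\varphi\|^2$. Then there are functions $w_\omega$ such that $w_\omega(x)$ depends on $x$ only through $\rec_\omega(x)$, vanishes for $x\notin A$, is at most $60^\ell$ in magnitude, and satisfies
\[
\big\|\E_\omega w_\omega-\varphi\big\|\le\|\varphi\|/5 .
\]
\end{lemma}
\begin{proof}
Consider the polynomials
\[
V(z)=\sum_{i=0}^{\ell}\binom{10\ell-1+i}{i}(1-z)^i,\qquad \Phi(z)=z^{10\ell}V(z).
\]
For $z\in[0,1]$, the value $\Phi(z)$ is the probability of at most $\ell$ failures in $11\ell$ independent trials with success probability $z$. (The index $i$ counts the failures before success number $10\ell$.) The expected number of failures is $11\ell(1-z)$, so $0\le1-\Phi(z)\le\min\{1,11(1-z)\}$. It follows that
\begin{equation}\label{eq:filter}
(1-\Phi(\theta^2))^2\le22(1-\theta)\qquad\text{for }\theta\in[-1,1].
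\end{equation}

The absolute values of the coefficients of $V$ sum to at most $2^\ell\binom{11\ell}{\ell}\le(22e)^\ell\le60^\ell$. Hence $v=V(P^2)\varphi$ satisfies $|v|\le60^\ell$ and $\|v\|\le60^\ell\|\varphi\|$. Moreover $P^Tv=\Phi(P^2)\varphi$. Expanding $\varphi$ in eigenfunctions of $P$ and using (\ref{eq:filter}), we get
\[
\|P^Tv-\varphi\|^2\le22\,\cE(\varphi)\le\|\varphi\|^2/100 .
\]

Let $w_\omega(x)=0$ if $\rec_\omega(x)=\bot$. Otherwise let $w_\omega(x)$ be the value of $v$ at the endpoint of the walk from $x$. A walk that starts outside $A$ dies at once, so $w_\omega$ has the first three properties. Whether $\omega$ is good depends only on its pairs $(h_1,j_1),\dots,(h_T,j_T)$. Therefore
\[
P^Tv-\E_\omega w_\omega=\E_\omega\big[\one_{\omega\text{ not good}}\;P_{h_1,j_1}\cdots P_{h_T,j_T}v\big].
\]
By Lemma~\ref{lem:good} and the inequality $60(3/4)^{20}<1/2$, this has norm at most $n^{r/2}2^{-\ell}\|\varphi\|\le\|\varphi\|/16$. The triangle inequality finishes the proof.
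\end{proof}

\section{A Useful Sensitivity Result}\label{sec:sens}

Along an edge of a cube, two of the $p_i$ can change sign while their product stays the same. We show that this cannot happen in many directions at one vertex unless the product varies substantially nearby.

For $Q:\{0,1\}^r\to\R$ define
\[
\Delta_SQ=\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}Q(S'),\qquad B(Q)=\sum_{S\subseteq[r]}(\Delta_SQ)^2 .
\]
The numbers $\Delta_SQ$ are the multilinear coefficients of $Q$, so $Q(S)=\sum_{S'\subseteq S}\Delta_{S'}Q$.

\begin{theorem}\label{thm:sens}
There is a constant $C_0=C_0(k,d)$ for which the following holds for every $r$. Let $p_1,\dots,p_k$ be nowhere zero functions of degree at most $d$ on $\{0,1\}^r$, and let $Q=p_1\cdots p_k$. Let $\nu$ be the number of $j\in[r]$ such that $p_i(\{j\})p_i(\emptyset)<0$ for some $i$. Then
\begin{equation}\label{eq:sens}
\nu\,Q(\emptyset)^2+\sum_{j=1}^r\big(Q(\{j\})-Q(\emptyset)\big)^2\le C_0B(Q).
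\end{equation}
Moreover, for a uniformly random $S_0\subseteq[r]$,
\begin{equation}\label{eq:avgB}
\E_{S_0}\big[B\big(S\mapsto Q(S\triangle S_0)\big)\big]\le5^D\E_{S_0}[Q(S_0)^2].
\end{equation}
\end{theorem}

It matters that (\ref{eq:sens}) holds at a prescribed vertex. We will apply it at points where $f=1$, and these may be too rare to affect a bound on average sensitivity.

\subsection{Proof of Theorem~\ref{thm:sens}}

We use the following claim, proved in the next subsection.

\begin{claim}\label{claim:ramsey}
There is an $m=m(D)$ with the following property. Suppose $p$ and $p^*$ have degree at most $D$ on $\{0,1\}^m$, that $p(\emptyset)=p^*(\emptyset)=1$, and that $1/2\le pp^*\le2$ everywhere. Then $p(\{j\})>0$ for some $j$.
\end{claim}

Some $p_i$ changes sign in at least $\nu/k$ directions. Choose $\lfloor\nu/(km)\rfloor$ disjoint groups of $m$ such directions. Each group $G$ satisfies
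\[
\sum_{\emptyset\ne S\subseteq G}|\Delta_SQ|>|Q(\emptyset)|/2 .
\]
Indeed, otherwise $Q/Q(\emptyset)\in[1/2,3/2]$ on all subsets of $G$. Then $p_i$ and $\prod_{i'\ne i}p_{i'}$, each divided by its value at $\emptyset$, would contradict the claim.

By Cauchy--Schwarz, the nonempty subsets of each group contribute at least $2^{-m-2}Q(\emptyset)^2$ to $B(Q)$. The empty set contributes $Q(\emptyset)^2$. Hence
\[
B(Q)\ge\frac{\nu}{km}\,2^{-m-2}Q(\emptyset)^2 .
\]
The sum over $j$ in (\ref{eq:sens}) is the contribution of the singletons to $B(Q)$. So (\ref{eq:sens}) holds with $C_0=km2^{m+2}+1$.

For (\ref{eq:avgB}), write $Q=\sum_{|G|\le D}\hat Q(G)\chi_G$, where $\chi_G(S)=(-1)^{|G\cap S|}$. Applying $\Delta_S$ to the translate of $Q$ by $S_0$ gives $(-2)^{|S|}\sum_{G\supseteq S}\hat Q(G)\chi_G(S_0)$. By Parseval's identity, the left side of (\ref{eq:avgB}) equals $\sum_G5^{|G|}\hat Q(G)^2$, which is at most the right side. \qed

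\subsection{Proof of Claim~\ref{claim:ramsey}}

We would like to symmetrize and apply Markov's inequality, as Nisan and Szegedy \cite{NS94} do. Symmetrization does not respect products, so we first pass to a subcube on which it nearly does.

Put $u=100D^3$ and $\Gamma=(D+1)u^D$. By Lagrange interpolation, a univariate polynomial of degree at most $D$ that is bounded by $1$ in magnitude at $D+1$ integers of $[0,u]$ is bounded by $\Gamma$ at $0$.

Color a set $S$ \emph{large} if $|p(S)|>4\Gamma$, and \emph{small} if $|p(S)|<1/(4\Gamma)$. Otherwise give it the color $\lfloor\log_2|p(S)|\rfloor$. The number of colors depends only on $D$. For $m$ large enough, Ramsey's theorem gives $u$ coordinates on which the color of a set depends only on its size. Restrict $p$ and $p^*$ to subsets of these coordinates, and let $\bar p$ and $\bar p^*$ be the symmetrizations.

On a large level $t$ we have $|\bar p^*(t)|\le1/(2\Gamma)$. Since $\bar p^*(0)=1$, there are at most $D$ large levels. Likewise $\bar p(0)=1$ shows that there are at most $D$ small levels. On a level with numerical color $c$ we have $|p|\le2^{c+1}$ and $|p^*|\le2^{1-c}$. So the polynomial $w=\bar p\,\bar p^*$, of degree at most $2D$, satisfies $|w(t)|\le4$ for all but at most $2D$ integers $t\in[0,u]$.

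Let $L=\max_{[0,u]}|w|$. Markov's inequality gives $|w'|\le8D^2L/u$ on $[0,u]$. Every point of $[0,u]$ is within $2D+1\le3D$ of an integer in $[0,u]$ at which $|w|\le4$. Hence $L\le4+24D^3L/u$, which gives $L\le6$, and so $|w'|<1$ on $[0,u]$.

Suppose now that $p(\{j\})<0$ for all $j$. Then $\bar p(1)<0$, so $w$ has a root in $(0,1)$. This is incompatible with $w(0)=1$ and $|w'|<1$. \qed

\section{A Useful Algorithmic Tool}\label{sec:tool}

We use the boosting update of \cite{TTV09}, in the version that truncates after every step. The additional point is a bound on the cost of evaluating the result when the tests query earlier hypotheses.

From now on $\Omega_0\subseteq\Omega$ is a set whose membership can be decided in time $\poly(K)$. The target and the hypotheses will vanish outside $\Omega_0$. Except in Theorem~\ref{thm:symmetric} we will take $\Omega_0=\Omega$.

\begin{definition}[Hybrids and local tests]
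For $Y\subseteq\Omega$, let $\Hyb_Y(x)$ be the set of points obtainable from $x$ by finitely many operations of the following kind: choose a block $J$ and a point $y\in Y$, and overwrite the coordinates in $J$ with $y_J$. A test is \emph{$Y$-local for $g$} if it is given by a procedure that on input $x$ queries $g$ only on $\Hyb_Y(x)$.
\end{definition}

\begin{theorem}\label{thm:boost}
Let $f:\Omega\to\{0,1\}$ vanish outside $\Omega_0$, let $\gamma>0$, and let $\psi_0,\dots,\psi_{t-1}$ be tests. Define $g_0=0$ and
\[
g_{i+1}=\one_{\Omega_0}\cdot\min\{1,\max\{0,g_i+\gamma\psi_i\}\}.
\]
\begin{enumerate}
\item[(i)] If $\ip{f-g_i,\psi_i}\ge\gamma$ for all $i<t$, then $t\le1/\gamma^2$.
\item[(ii)] If each $\psi_i$ is $Y$-local for $g_i$, then $g_t$ can be tabulated on $\Hyb_Y(x)$ with at most $t(1+r|\cH||Y|)^{r|\cH|}$ runs of the test procedures, whose queries are all answered by table lookup.
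\end{enumerate}
\end{theorem}
\begin{proof}
Truncation and multiplication by $\one_{\Omega_0}$ do not increase the distance to $f$ at any point. So
\[
\|f-g_{i+1}\|^2\le\|f-g_i\|^2-2\gamma\ip{f-g_i,\psi_i}+\gamma^2\le\|f-g_i\|^2-\gamma^2,
\]
which proves (i).

If a sequence of overwrites uses the same block twice, then deleting the earlier use does not change the outcome. Every hybrid therefore arises from at most $r|\cH|$ overwrites, and $|\Hyb_Y(x)|\le(1+r|\cH||Y|)^{r|\cH|}$. Also $\Hyb_Y(z)\subseteq\Hyb_Y(x)$ for every $z\in\Hyb_Y(x)$. So a table of $g_i$ on $\Hyb_Y(x)$ answers every query needed to tabulate $g_{i+1}$ on the same set. This proves (ii).
\end{proof}

\section{Our Main Results}\label{sec:main}

We first define the statistics and prove the Chow-type theorem for them. The learning algorithms then follow by boosting.

Let $r$ be an even constant with $r\ge2\cdot10^4\cdot5^{D+1}C_0$. Put $i_0=\lceil\log_2(8/\eps)\rceil$ and $\beta=\eps/(4i_0)$. Take $\alpha$ from Theorem~\ref{thm:outlier} and set $\tau=10^{-7}\eps\alpha$. With these choices $M$ and $60^\ell$ are at most $\poly(K)$.

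The \emph{bands} of a function $g:\Omega\to[0,1]$ are the sets
\[
\{\eta<g\le2\eta\}\quad\text{and}\quad\{\eta<1-g\le2\eta\},\qquad \eta=2^{-2},2^{-3},\dots,2^{-i_0}.
\]
Note that $\eta\ge\eps/16$. To draw the random family $\cT(g)$, choose a band $R$ uniformly at random and apply Theorem~\ref{thm:outlier} to it, obtaining $A$ and $e_1,\dots,e_N$. Then draw two independent seed sequences $\omega,\omega'$ for the walk on $A$. The family consists of:
\begin{itemize}
\item the test $1-2g$;
\item the \emph{moment tests} $x\mapsto\pm I\,e_a(X_S)\,e_{a'}(X_{S'})$, for $a,a'\in[N]$ and $S,S'\subseteq[r]$, where the cube through $x$ is formed with the first seed of $\omega$;
\item the \emph{walk tests}, which are all $\{-1,1\}$-valued functions of $(\rec_\omega(x),\rec_{\omega'}(x))$.
\end{itemize}
Each of these tests is $Y$-local for $g$, where $Y$ consists of the $2TM$ anchors of $\omega$ and $\omega'$.

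\begin{theorem}\label{thm:chow}
There is a $\lambda\ge1/\poly(K)$, independent of $\mu$ and $s$, with the following property. Let $f=\one_{\Omega_0}f_0$ with $f_0\in\cC$, and let $g:\Omega\to[0,1]$ vanish outside $\Omega_0$. If $\E|f-g|\ge\eps$, then with probability at least $\lambda$ some $\psi\in\cT(g)$ has $\ip{f-g,\psi}\ge\lambda$.
\end{theorem}

\begin{proof}
The largest correlation in $\cT(g)$ lies in $[0,1]$. It therefore suffices to bound its expectation from below by $2\lambda$.

\medskip
\noindent\emph{Step 1: a band of noticeable measure.}
Since $f$ is $\{0,1\}$-valued,
\[
\E|f-g|=\ip{f-g,1-2g}+2\E[g(1-g)].
\]
If the first term is at least $\eps/2$ we are done. Otherwise $\E[g(1-g)]\ge\eps/4$. As $g(1-g)\le\min\{g,1-g,1/4\}$, it follows that $\min\{g,1-g\}>\eps/8$ with probability at least $\eps/2$. This event is covered by the bands, and there are at most $2i_0$ of them. So some band $R$ has $\mu(R)\ge\beta$.

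With probability at least $1/(4i_0)$, this band is chosen and the conclusion of Theorem~\ref{thm:outlier} holds for the polynomial $q$ of $f_0$. Condition on such an outcome and rescale $q$ as in that theorem. Let $\xi$ be the expectation, over $\omega$ and $\omega'$, of the largest correlation of $f-g$ with a moment test or a walk test. We will show that
\begin{equation}\label{eq:goal}
\xi\ge\frac{\eta\alpha}{16}\cdot\min\Big\{\frac1{5^rN},\ \frac1{60^{2\ell}}\Big\},
\end{equation}
which proves the theorem.

Both kinds of test are closed under negation. Replacing $(f,g)$ by $(1-f,1-g)$ if necessary, we may therefore assume that
\[
\eta\le g\le2\eta\le1/2\quad\text{on }A.
\]
Every band lies in $\Omega_0$, so on $A$ the value of $f$ is determined by the signs of the $p_i$. We may also assume $\xi\le\eta\alpha/(16\cdot5^rN)$, since otherwise (\ref{eq:goal}) holds.

\medskip
\noindent\emph{Step 2: the function $\varphi=\one_Afq$ has small energy.}
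In this step expectations are over $x\sim\mu$ and one seed. Put $\Lambda=\E[Iq(x)^2]$. By Lemma~\ref{lem:cube}(i), $\Lambda\ge\alpha-\tau\ge\alpha/2$. Hence $4N5^r\xi\le\eta\Lambda/2$.

Expand $q=\sum_ac_ae_a$ and use $\|c\|_1^2\le4N$. The moment tests then give, for all $S$ and $S'$,
\begin{equation}\label{eq:moments}
\big|\E[(f(x)-g(x))\,I\,q(X_S)q(X_{S'})]\big|\le4N\xi .
\end{equation}
Taking $S=S'=\emptyset$ yields
\begin{equation}\label{eq:norm}
\|\varphi\|^2\ge\E[If(x)q(x)^2]\ge\eta\Lambda-4N\xi\ge\eta\Lambda/2\ge\eta\alpha/4 .
\end{equation}

When $I=1$, write $B$ for $B(S\mapsto q(X_S))$. Parts (ii) and (iii) of Lemma~\ref{lem:cube}, together with (\ref{eq:avgB}), give $\E[IB]\le5^D\Lambda$. Now $B$ is a quadratic form in the values $q(X_S)$, and the absolute values of its coefficients sum to at most $\sum_S4^{|S|}=5^r$. So (\ref{eq:moments}) and (\ref{eq:norm}) imply
\begin{equation}\label{eq:fB}
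\E[If(x)B]\le2\eta5^D\Lambda+4N5^r\xi\le(4\cdot5^D+1)\,\eta\Lambda/2\le5^{D+1}\|\varphi\|^2 .
\end{equation}

We now evaluate (\ref{eq:energy}). Its first term is at most $\tau$, because $|\varphi|\le\one_A$. When $I=1$, both $x$ and $x'$ lie in $A$, and $(\varphi(x)-\varphi(x'))^2$ equals
\[
f(x)f(x')(q(x)-q(x'))^2+f(x)(1-f(x'))q(x)^2+f(x')(1-f(x))q(x')^2 .
\]
After multiplication by $I$, the last two terms have equal expectations by Lemma~\ref{lem:cube}(ii). Thus
\[
\cE(\varphi)\le\tau+\E\Big[If(x)\Big((q(x)-q(x'))^2+\one_{f(x')\ne f(x)}\,q(x)^2\Big)\Big].
\]
The direction $j$ is uniform and independent of the cube, and $f(x')\ne f(x)$ requires some $p_i$ to change sign. So (\ref{eq:sens}) and (\ref{eq:fB}) give
\[
\cE(\varphi)\le\tau+\frac{C_0}{r}\E[If(x)B]\le\tau+5\cdot10^{-5}\|\varphi\|^2\le10^{-4}\|\varphi\|^2 .
\]
The last inequality uses $\tau\le10^{-5}\eta\alpha$ and (\ref{eq:norm}).

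\medskip
\noindent\emph{Step 3: a walk test correlates.}
Apply Lemma~\ref{lem:records} and put $w=\E_\omega w_\omega$. Since $\varphi$ vanishes where $f=0$,
\[
\|fw\|\ge\tfrac45\|\varphi\|\qquad\text{and}\qquad\|(1-f)w\|\le\tfrac15\|\varphi\| .
\]
The function $w$ is supported on $A$. There $f-g\ge1/2$ if $f=1$, and $f-g\ge-1/2$ if $f=0$. Consequently
\[
\E_{\omega,\omega'}\ip{f-g,w_\omega w_{\omega'}}=\ip{f-g,w^2}\ge\tfrac12\big(\tfrac{16}{25}-\tfrac1{25}\big)\|\varphi\|^2\ge\frac{\eta\alpha}{16}.
\]
For fixed $\omega$ and $\omega'$, the function $60^{-2\ell}w_\omega w_{\omega'}$ takes values in $[-1,1]$ and depends only on the two records. It is therefore a convex combination of walk tests. Hence $\xi\ge60^{-2\ell}\eta\alpha/16$, and (\ref{eq:goal}) follows.
\end{proof}

We next give a learner whose running time depends on the support size $s$. It tolerates a small amount of label noise, which will allow us to remove that dependence. Here and below, the hypothesis is a program that can be evaluated within the stated running time.

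\begin{proposition}\label{prop:learn}
Let $f=\one_{\Omega_0}f_0$ with $f_0\in\cC$, and let $\lambda$ be as in Theorem~\ref{thm:chow}. Suppose we receive independent examples $(x,y)$ with $x\sim\mu$, $y\in\{0,1\}$ and $\Pr[y\ne f(x)]\le\lambda/8$. In time $s^{O(1)}K^{O(\log n)}$ we can find, with probability at least $9/10$, a hypothesis that differs from $f$ on a set of $\mu$-measure at most $2\eps$.
\end{proposition}
\begin{proof}
Run the iteration of Theorem~\ref{thm:boost} with $\gamma=\lambda/2$, for at most $4/\lambda^2+1$ rounds. A round with current hypothesis $g$ proceeds as follows.
\begin{enumerate}
\item Draw $\lceil\lambda^{-1}\ln(100/\lambda^2)\rceil$ independent copies of $\cT(g)$. The samples from $\mu$ that this requires are fresh examples with their labels discarded.
\item Draw a fresh labeled sample. Find the test $\psi$ in these families that maximizes the empirical mean of $(y-g(x))\psi(x)$.
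\item If this mean is at least $3\lambda/4$, update $g$ using $\psi$. Otherwise stop and output $\one_{g\ge1/2}$.
\end{enumerate}
The best walk test of a family is found by grouping the sample according to the pair of records, and taking the sign of the sum of $y-g(x)$ in each group. Pairs that do not occur get the value $1$.

The number of pairs of records is at most $(s^{r/2}M^T+1)^2=s^{O(1)}K^{O(\log n)}$. The logarithm of the number of distinct tests on the support of $\mu$ obeys a bound of the same form. By Hoeffding's inequality, samples of size $s^{O(1)}K^{O(\log n)}$ bring all empirical means in all rounds within $\lambda/8$ of their expectations, with probability at least $19/20$. Allowing for the label noise, each mean is then within $\lambda/4$ of $\ip{f-g,\psi}$.

Assume this happens. Every accepted test has correlation at least $\gamma$, so the algorithm stops by Theorem~\ref{thm:boost}(i). In a round with $\E|f-g|\ge\eps$, Theorem~\ref{thm:chow} shows that some candidate has correlation at least $\lambda$, except with probability $\lambda^2/100$. Such a candidate prevents the algorithm from stopping. These exceptional probabilities sum to at most $1/20$. Hence, with probability at least $9/10$, the final $g$ has $\E|f-g|<\eps$, and the output has error at most $2\eps$.

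It remains to bound the time. The whole run uses $\poly(K)$ anchors, and $r|\cH|=O(\log n)$. By Theorem~\ref{thm:boost}(ii), any hypothesis or candidate test can be evaluated at a point with $K^{O(\log n)}$ runs of test procedures. A run takes $\poly(K)$ time, apart from lookups in tables of size $s^{O(1)}K^{O(\log n)}$. The values of all tests and hypotheses are rationals with $\poly(K)$ bits.
\end{proof}

Our first main theorem follows by rounding each coordinate to one of a few sampled values.

\begin{theorem}\label{thm:product}
For all $k,d\ge1$ there are a constant $C$ and an algorithm with the following guarantee. Let $\mu$ be any product distribution on $\Omega$ and let $f\in\cC$. Given $n,b,\eps$, a parameter $\delta\in(0,1/2]$, and independent examples $(x,f(x))$ with $x\sim\mu$, the algorithm runs in time
\[
(nb/\eps)^{C\log n}\cdot\poly(\log(1/\delta)).
\]
With probability at least $1-\delta$ it outputs a hypothesis $H$ with $\Pr_{x\sim\mu}[H(x)\ne f(x)]\le\eps$.
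\end{theorem}
\begin{proof}
Let $\kappa=\min\{\lambda/8,\eps\}$ and $s=\lceil100n(2D+1)/\kappa\rceil\le\poly(K)$. This choice is not circular, because $\lambda$ does not depend on $s$. Draw $z^1,\dots,z^s\sim\mu$. Let $\rho(x)_i$ be the largest of $z_i^1,\dots,z_i^s$ that does not exceed $x_i$, or $z_i^1$ if there is none.

Round the coordinates of $x\sim\mu$ one at a time. When coordinate $i$ is rounded, the other coordinates are independent of $x_i,z_i^1,\dots,z_i^s$. Condition on them. The real line then splits into at most $2D+1$ intervals, some of them single points, on each of which $f$ is constant as a function of coordinate $i$. Rounding can change $f$ only if $x_i$ is the unique smallest of those values among $x_i,z_i^1,\dots,z_i^s$ that lie in its interval. By exchangeability this has probability at most $(2D+1)/(s+1)$. Summing over $i$ and applying Markov's inequality, we find that
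\[
\Pr_x[f(x)\ne f(\rho(x))]\le\kappa
\]
with probability at least $0.99$ over $z^1,\dots,z^s$.

For fixed $z^1,\dots,z^s$, the point $\rho(x)$ has a product distribution whose marginals take at most $s$ values. Apply Proposition~\ref{prop:learn} to the examples $(\rho(x),f(x))$, and compose its output with $\rho$. With probability at least $0.89$ the result has error at most $3\eps$. To finish, run this procedure $O(\log(1/\delta))$ times with $\eps/6$ in place of $\eps$, estimate each error to within $\eps/4$ on fresh examples, and keep the best hypothesis.
\end{proof}

The second main theorem uses the freedom to choose $\Omega_0$. It applies in particular to the distribution that \cite{DDS12} associates with the Shapley values.

\begin{theorem}\label{thm:symmetric}
The conclusion of Theorem~\ref{thm:product} also holds, with $b=1$, when the examples are drawn from an arbitrary unknown permutation-invariant distribution on $\{0,1\}^n$.
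\end{theorem}
\begin{proof}
Such a distribution is a mixture of the uniform distributions on the levels $\{x:\sum_ix_i=t\}$. Estimate the mass of each level to within $\eps/(8(n+1))$, and discard the levels whose estimate is below $\eps/(4(n+1))$. The discarded mass is at most $3\eps/8$. Each remaining level has mass at least $\eps/(8(n+1))$, so labeled examples from it can be obtained by rejection sampling.

For a remaining level $t$, let $\Omega_0$ be that level and let $\mu$ be the $(t/n)$-biased product distribution on $\{0,1\}^n$. Since $t$ is a most likely weight under $\mu$, we have $\mu(\Omega_0)\ge1/(n+1)$. We can simulate examples of $\one_{\Omega_0}f$ under $\mu$. Draw $x\sim\mu$. If $x\notin\Omega_0$, label it $0$, and otherwise replace it by a labeled example from level $t$.

Proposition~\ref{prop:learn}, with its confidence amplified as above, gives a hypothesis of $\mu$-error at most $\eps/(2(n+1))$. Its error on level $t$ is then at most $\eps/2$. Using the appropriate hypothesis on each level gives total error at most $\eps$.
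\end{proof}

\section{Conclusions and Future Work}\label{sec:concl}

We have shown that independence of the coordinates suffices to learn, in quasi-polynomial time, any set defined by a bounded number of polynomial inequalities of bounded degree.

The main question we leave open is whether time $\poly(n,b,1/\eps)$ is possible for all fixed $k$ and $d$. The factor $\log n$ enters our exponent in two places, the number of records and the number of hybrids. The number of boosting rounds and the inverse of the correlation gained in each are already polynomial.

A second question concerns the dependence on $k$ and $d$. The class contains all parities of $kd$ variables, so statistical query algorithms need time $n^{\Omega(kd)}$ \cite{BFJ94}. Can our exponent be made polynomial in $kd$ and $\log n$?

\appendix
\section*{Appendix}

\section{Finding a set on which the target polynomial is well scaled}\label{app:outlier}

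\begin{proof}[Proof of Theorem~\ref{thm:outlier}]
For a sample size $t$ put
\[
L=\big\lceil N\ln\big((t+1)W^4\big)\big\rceil,\qquad \theta=\frac{4L}{\beta t},\qquad \kappa=\frac{\beta}{16L}.
\]
Choose $t$ to be at least a sufficiently large constant times $N^2/\kappa^2$. Since $L$ depends only logarithmically on $t$, some $t\le\poly(K)$ suffices.

\medskip
\noindent\emph{The algorithm.}
Draw $t$ points from $\mu$, and let $\mathcal X$ be the multiset of those in $R$. Maintain the matrix
\[
\Sigma=W^{-2}\,\mathrm{Id}+\sum_{x\in\mathcal X}\mm(x)\mm(x)^{\top}.
\]
As long as some $x\in\mathcal X$ has $\mm(x)^\top\Sigma^{-1}\mm(x)>\theta$, delete it and update $\Sigma$. At the end, set
\[
A=\{x\in R:\ \mm(x)^\top\Sigma^{-1}\mm(x)\le\theta\},
\]
so that $\mathcal X\subseteq A$. Compute a rational matrix $G$ with $\frac14(\theta\Sigma)^{-1}\preceq G^\top G\preceq(\theta\Sigma)^{-1}$. This can be done by symmetric Gaussian elimination, rounding the square roots of the pivots down to powers of two. Let $(e_1(x),\dots,e_N(x))^\top=G\mm(x)$. Then $\sum_ae_a^2\le1$ on $A$.

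\medskip
\noindent\emph{The analysis.}
Consider the sets obtained by intersecting $R$ with at most two polynomial inequalities of degree at most $2D$. They form a family of VC dimension $O(N^2)$. With probability at least $1/2$, the original $t$ points estimate the measure of every such set to within $\kappa/2$. Assume this happens and that $\mu(R)\ge\beta$. Then initially $|\mathcal X|\ge\beta t/2$.

Each deletion multiplies $\det\Sigma$ by $1-\mm(x)^\top\Sigma^{-1}\mm(x)\le e^{-\theta}$. The eigenvalues of $\Sigma$ always lie between $W^{-2}$ and $(t+1)W^2$. So there are at most $L/\theta=\beta t/4$ deletions, and $\mathcal X$ remains nonempty. By Fact~\ref{fact:weights} we have $W^{-2}\|\qq\|_2^2\le1\le q(x)^2$ for every $x\in\Omega$. Hence
\[
\sum_{x\in\mathcal X}q(x)^2\ge\tfrac12\,\qq^\top\Sigma\qq .
\]

Rescale $q$ so that $\theta\,\qq^\top\Sigma\qq=1$. Cauchy--Schwarz gives $|q|\le1$ on $A$. The coefficient vector $c$ of $q$ in the basis $(e_a)$ satisfies $\|c\|_2^2=\qq^\top(G^\top G)^{-1}\qq\le4$.

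Finally, the mean of $\one_Aq^2$ over the original sample is at least $1/(2\theta t)=2\kappa$. This function is bounded by $1$, so at least a $\kappa$ fraction of the sample lies in $A\cap\{q^2\ge\kappa\}$. That set belongs to the family above, and therefore has measure at least $\kappa/2$. Thus $\E[\one_Aq^2]\ge\kappa^2/2$, and we take $\alpha=\kappa^2/2$.
\end{proof}

\end{document}
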